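# Classification of nuclear $\mathcal Z$-stable C\*-algebras with arbitrary ideal structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all separable, nuclear, $\mathcal Z$-stable C\*-algebras up to stable isomorphism. We assume neither simplicity, nor pure infiniteness, nor the universal coefficient theorem (UCT). The invariant consists of the cone of traces, the ideal-related $KK$-class, and a pairing between them. The pairing is a $KK$-class with values in an ideal of $M(A\otimes\mathcal W)$, where $\mathcal W$ is the Razak–Jacelon algebra. It vanishes for $\mathcal Z_0$-stable algebras. For algebras with one nontrivial ideal, under the UCT, the invariant reduces to $K$-theory and traces.

## 1. Introduction

Lin and Ng [LN] classified certain nuclear C\*-algebras whose only nontrivial ideal is $\mathcal W$, as a step towards classifying non-simple algebras with traces. The best abstract classification results known to us are the following.

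* **No finite traces.** Separable nuclear stable $\mathcal O_\infty$-stable algebras are classified by ideal-related $KK$-theory (Kirchberg [Ki], Gabe [G1]).
* **No $K$-theory.** The algebras $A\otimes\mathcal W\otimes\mathcal K$, for $A$ separable and nuclear, are classified by their trace cones (OpenAI [O], answering a question of Robert).
* **No ideals.** Simple separable nuclear $\mathcal Z$-stable UCT algebras are classified by $K$-theory and traces, by the work of many authors; see [GoLN, GL, CGSTW]. Without the UCT there are rigidity theorems for simple algebras, given a suitable embedding [S2] or homotopy equivalence [CDS].
* **Special extensions.** There are classifications of extensions under hypotheses of fullness or of pure infiniteness, for instance of the corona [R3, ERR, LN, GLN, NW].

We treat traces, $K$-theory and ideals together, with no restriction on any of them.

### The invariant

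Let $T(A)$ be the topological cone of lower semicontinuous traces $A_+\to[0,\infty]$, not necessarily densely finite [ERS]. We identify $T(A\otimes\mathcal W)$ and $T(A\otimes\mathcal Z)$ with $T(A)$. A cone isomorphism $F:T(B)\to T(A)$ identifies $\operatorname{Prim}A$ and $\operatorname{Prim}B$ with one space $X$. We write $A(U)$ for the ideal corresponding to an open set $U\subseteq X$. For separable nuclear stable $A$ and $B$, the existence and uniqueness theorems of [O] give:

**(O)** *$F$ is induced by an isomorphism $\Phi:A\otimes\mathcal W\to B\otimes\mathcal W$. Any two homomorphisms $A\otimes\mathcal W\to B\otimes\mathcal W$ inducing $F$ are approximately unitarily equivalent.*

Let $D$ be separable with $\operatorname{Prim}D=X$. Extend each $\tau\in T(D)$ canonically to $M(D)$, and put $\|y\|_\tau^2=\tau(y^*y)$. Write $\operatorname{Ped}$ for the Pedersen ideal.

**Definition.** Let $N^0_D(U)$ be the set of $y\in M(D)$ for which there is $d\in\operatorname{Ped}(D(U))_+$ with the following property: for each $\varepsilon>0$, some $y'\in\operatorname{Ped}(D(U))$ satisfies
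$$\|y-y'\|_\tau^2\le\varepsilon\,\tau(d)\qquad\text{for all }\tau\in T(D).$$
Let $N_D(U)$ be the norm closure of $N_D^0(U)$, and put $N_D=N_D(X)$.

These are ideals of $M(D)$, and they are carried along by isomorphisms. By Lemma 3.1 there is a homomorphism
$$\iota_A:A\to N_{A\otimes\mathcal W},\qquad \iota_A(a)=a\otimes1 .$$
Its ideal-related $KK$-class is our pairing. For $A=\mathbb C$ the target is $M(\mathcal W)$, whose $K_0$-group $\mathbb R$ underlies the results of [LN].

We call $\kappa\in KK_X(A,B)$ **compatible** with $F$, or with $\Phi$, if
$$[\iota_B]\circ\kappa=[\Phi\circ\iota_A]\quad\text{in }KK_X(A,N_{B\otimes\mathcal W}).\tag{1}$$
By (O) and Proposition 7.1, this does not depend on the choice of $\Phi$.

### Results

**Theorem A.** *Let $A$ and $B$ be separable, nuclear, stable, $\mathcal Z$-stable C\*-algebras. Then $A\cong B$ if and only if there are a cone isomorphism $F:T(B)\to T(A)$ and an invertible $\kappa\in KK_X(A,B)$ compatible with $F$.*

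*The isomorphism can be chosen to induce $F$ and to agree with $\kappa$ in $KK_X(A,\ell^\infty(B)/c_0(B))$, hence on the $K$-theory of every subquotient.*

**Theorem B.** *A homomorphism between such algebras is approximately unitarily equivalent to an isomorphism if and only if it induces an isomorphism of trace cones and a $KK_X$-equivalence.*

Let $\mathcal Z_0$ be the classifiable, monotracial, stably projectionless algebra with $K_*(\mathcal Z_0)=(\mathbb Z,0)$ [GL].

**Corollary C.** *Let $A,B$ be separable and nuclear. Then $A\otimes\mathcal Z_0\otimes\mathcal K\cong B\otimes\mathcal Z_0\otimes\mathcal K$ if and only if there is a cone isomorphism $T(B)\cong T(A)$ such that $A$ and $B$ are $KK_X$-equivalent over the resulting space $X$.*

Stable $\mathcal O_\infty$-stable algebras and $\mathcal W$-stable algebras absorb $\mathcal Z_0$. So Corollary C already contains the isomorphism theorems of both [Ki] and [O].

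Now suppose $B$ has exactly one nontrivial ideal $I$. Let $\operatorname{Aff}(I)$ and $\operatorname{Aff}(B)$ be the spaces of continuous linear real functions on the cones of densely finite traces. Restriction of traces induces a map $\operatorname{Aff}(I)\to\operatorname{Aff}(B)$, whose cokernel we write as $\operatorname{Aff}(B)/\operatorname{Aff}(I)$. In Section 8 we obtain pairings
$$K_0(I)\to\operatorname{Aff}(I),\qquad K_0(B)\to\operatorname{Aff}(B),\qquad K_0(B/I)\to\operatorname{Aff}(B)/\operatorname{Aff}(I).\tag{2}$$
The first two are the usual ones.

**Corollary D.** *Consider separable, nuclear, stable, $\mathcal Z$-stable algebras with exactly one nontrivial ideal, whose ideal and quotient satisfy the UCT. Two of them are isomorphic if and only if there are isomorphisms of their six-term exact sequences and of their trace cones which intertwine the pairings (2).*

Here the extensions need not be full, the coronas need not be purely infinite, and the trace spaces are arbitrary.

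For general $X$, as in Kirchberg's theorem, we do not reduce $KK_X$-equivalence to $K$-theory. We use [O] only to pass from $F$ to $\Phi$. With $\Phi$ as the given datum, Theorem A is independent of [O].

### Method

We lift a tracially multiplicative map through an extension, following Schafhauser [S1] and [CGSTW]. The rigidity argument is modelled on [S2]. As in [O], each ideal has its own ideal of negligible errors.

There are two main new points. First, $\mathcal Z$-stability lets a map absorb every negligible representation (Lemma 4.1). Second, a homotopy witnessing (1) can be spread along a quasicentral approximate unit. This gives an approximate homomorphism that is invariant under reparametrisation up to unitary equivalence, and hence a genuine homomorphism. Multiplication by a commuting Haar unitary, which we use several times, also appears in [Act].

## 2. Background

Put $D_\infty=\ell^\infty(D)/c_0(D)$. We write $\varphi\approx\psi$ for approximate unitary equivalence, with unitaries in the unitisation. For stable codomains this agrees with the multiplier version and with approximate Murray–von Neumann equivalence [G2, §3]. For maps from a separable algebra into $D_\infty$, it is unitary equivalence in $(D^\sim)_\infty$.

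If $D$ is stable, $t_1,t_2,\dots\in M(D)$ denote isometries with $\sum t_lt_l^*=1$ strictly, and $\bigoplus y_l=\sum t_ly_lt_l^*$.

We use the following known facts.

**(F1)** If $D$ is separable and $\mathcal Z$-stable, then $d\mapsto d\otimes1$ is approximately unitarily equivalent to an isomorphism $D\to D\otimes\mathcal Z$ [TW]. Applying such isomorphisms coordinatewise shows that, for maps from a separable algebra into $D_\infty$, $\varphi\otimes1_{\mathcal Z}\approx\psi\otimes1_{\mathcal Z}$ implies $\varphi\approx\psi$.

If $D$ is also exact, it has strict comparison: if $d_\tau(a)\le\gamma\, d_\tau(b)$ for some $\gamma\in(0,1)$ and all $\tau\in T(D)$, then $a\precsim b$ [R2, ERS].

**(F2)** $\mathcal W$ is algebraically simple, monotracial and $KK$-contractible. It absorbs $\mathcal W$, $\mathcal Z$, $\mathcal Z_0$ and the universal UHF algebra $\mathcal Q$. Its trace-preserving endomorphisms are approximately inner [J, EGLN, Na].

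We fix a trace-preserving inclusion $\mathcal W\subset\mathcal Z$ [Ro1] and an approximate unit $(w_n)$ of $\mathcal W$. Thus $\mathcal W^\sim$ lies in both $\mathcal Z$ and $M(\mathcal W)$. The algebra $\mathcal Z$ contains a Haar unitary $z=e^{ik}$ with $\|k\|\le\pi$ [R2].

**(F3)** [KR, §4] Let $A$ be separable and nuclear, and let $\mathscr C$ be an operator convex cone of completely positive (c.p.) maps $A\to C$. A c.p. map $\rho$ lies in the point-norm closure of $\mathscr C$ if each $\rho(a)$ lies in the ideal generated by $\{\chi(a):\chi\in\mathscr C\}$.

**(F4)** [G2, Theorem 4.3] Let $A$ be separable and let $\varphi:A\to D_\infty$ be a homomorphism. Suppose $\varphi\approx r^*\varphi$ for every $r:\mathbb N\to\mathbb N$ tending to infinity, where $r^*(x_n)=(x_{r(n)})$. Then $\varphi$ is unitarily equivalent to a homomorphism into $D$.

**(F5)** [R1, Proposition 2.3.5] Let $\varphi:A\to B$ be an embedding of separable algebras. Suppose a unitary $u\in M(B)_\infty$ commutes with $\varphi(A)$ and satisfies $uBu^*\subseteq\varphi(A)_\infty$. Then $\varphi$ is approximately unitarily equivalent to an isomorphism.

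### Ideal-related $KK$-theory

An *$X$-algebra* is a C\*-algebra $C$ with an order-preserving assignment of ideals $C(U)$ to open sets $U\subseteq X$, with $C(X)=C$. A map is *equivariant* if it respects these ideals. A representation $\sigma$ of $E$ on a Hilbert $C$-module is equivariant if $\langle\xi,\sigma(e)\eta\rangle\in C(U)$ for $e\in E(U)$. All Hilbert modules are countably generated.

The group $KK_X(E,C)$ is defined using equivariant representations. For nonseparable $C$ we take the inductive limit over separable subalgebras. We call an $X$-algebra **admissible** if it is separable, nuclear, stable and $\mathcal Z$-stable, and its structure comes from a homeomorphism of its primitive ideal space with $X$.

**(K1)** $KK_X$ is a homotopy invariant, stable, additive category on separable $X$-algebras, with exterior products by ordinary $KK$-classes. Its elements are homotopy classes of equivariant Cuntz pairs, or equivalently of equivariant homomorphisms $qE\to C\otimes\mathcal K$ [G1, §12], [CG].

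**(K2)** Let $E,C$ be separable, and suppose an equivariant Cuntz pair $(\varphi,\psi)$ on $H_0$ is zero in $KK_X(E,C)$. Then there are an equivariant representation $\sigma$ on some $H$ and unitaries $u_n\in1+\mathcal K(H_0\oplus H)$ with $\operatorname{Ad}u_n\circ(\varphi\oplus\sigma)\to\psi\oplus\sigma$ pointwise. This is the Lin–Dadarlat–Eilers stable uniqueness theorem; see [Sz, Theorem C] for this generality.

**(K3)** Let $0\to I\to E\xrightarrow{\pi}A\to0$ be an extension of separable $X$-algebras, meaning that $\pi$ is equivariant and $I(U)=I\cap E(U)$. Suppose it has an equivariant c.p. contractive section $c$. Then it has a class in $KK_X^1(A,I)$, natural under pullback and zero for equivariantly split extensions. If the class is zero, there are equivariant representations $\sigma$ on a Hilbert $I$-module $H$ and $s$ on $I\oplus H$ such that $s(a)-(c(a)\oplus\sigma(a))$ is compact for all $a$.

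This is Kasparov's Ext picture [Bl, §§17.6, 18], in the ideal-related form of [Ki]. Kasparov's proofs apply unchanged, because they alter representations only by direct sums, tensor products and Stinespring dilations, all of which preserve equivariance.

**(K4)** For admissible $A,B$, an element of $KK_X(A,B)$ is invertible if its image in each $KK(A(U),B(U))$ is invertible. This holds in $E$-theory by [DM], and here $E_X=KK_X$ by [G3].

Suppose an $X$-algebra $C$ is an ideal in a C\*-algebra $M$, and $E$ is a separable $X$-algebra. Homomorphisms $\varphi,\psi:E\to M$ are **congruent** modulo $C$ if
$$\varphi(e)-\psi(e)\in C(U)\qquad\text{for all }U\text{ and all }e\in E(U).$$
They then form an equivariant Cuntz pair on the ideal of $C^*(\varphi(E),\psi(E))$ generated by their differences. Let $\langle\varphi,\psi\rangle\in KK_X(E,C)$ be its class, that is, the class of the associated map $qE\to C$.

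These classes are natural in $E$ and $C$, and invariant under point-norm homotopies of congruent pairs. They satisfy $\langle\varphi,\psi\rangle+\langle\psi,\chi\rangle=\langle\varphi,\chi\rangle$. For equivariant maps into $C$ we have $\langle\varphi,\psi\rangle=[\varphi]-[\psi]$.

**Lemma 2.1.** *Let $M$ be unital, let $k\in M$ be self-adjoint and let $v'\in M$ be unitary. Suppose $[k,\varphi(e)]$, $(v'-1)\varphi(e)$ and $\varphi(e)(v'-1)$ lie in $C(U)$ whenever $e\in E(U)$. Then $\langle\varphi,\operatorname{Ad}(e^{ik}v')\varphi\rangle=0$.*

*Proof.* The path $e^{itk}v'$ reduces us to $k=0$. Let $V_t\in M_2(M)$ be the conjugates of $v'\oplus1$ by scalar rotations, ending at $1\oplus v'$. Each $\operatorname{Ad}V_t\circ(\varphi\oplus0)$ is congruent to $\varphi\oplus0$, and the last equals $\varphi\oplus0$. ∎

We fix continuous functions $g_m:\mathbb T\to[-\pi,\pi]$ with $e^{ig_m(\zeta)}=\zeta$ outside an arc of normalised length $2^{-m}$.

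The next lemma is close to results of Dadarlat and of Carrión–Schafhauser on $KL$-equivalences. Give $B_\infty$ the ideals $B(U)_\infty$.

**Lemma 2.2.** *Let $A,B$ be admissible, and let $\kappa,\kappa'\in KK_X(A,B)$ agree in $KK_X(A,B_\infty)$. If $\kappa$ is invertible, so is $\kappa'$.*

*Proof.* By (K4) it suffices to show the following. If $C$ is separable and nuclear, and $x\in KK(C,C)$ vanishes in $KK(C,C_\infty)$, then $x^2=0$.

Choose a separable shift-invariant $S\subseteq\ell^\infty(C)$, containing $c_0(C)$ and the constants, such that $x$ vanishes in $KK(C,S/c_0(C))$. Let $\Delta:C\to S$ and $i:c_0(C)\to S$ be the inclusions. By half-exactness, $\Delta_*x=i_*y$ for some $y\in KK(C,c_0(C))$. Every coordinate of $y$ equals $x$. So $y$ is represented by Cuntz pairs $(\alpha_m,\beta_m)$ of class $x$ with $\|\alpha_m(c)-\beta_m(c)\|\to0$ for all $c$.

Choose $m(n)$ growing so fast that $\|\alpha_{m(n)}(c_n)-\beta_{m(n)}(c_n)\|\to0$ for all $(c_n)\in S$. The direct sum of these pairs defines $\omega\in KK(S,C)$. The class $\omega'=\omega-\omega\circ[\text{shift}]$ satisfies $\Delta^*\omega'=0$. Checking on each summand of $c_0(C)$ gives $i^*\omega'=x\circ[\mathrm{ev}_1]$. Hence $x^2=\omega'\circ i_*y=\omega'\circ\Delta_*x=0$. ∎

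## 3. Negligible sequences

Let $D$ be admissible. Consider the bounded sequences $(y_n)$ in $D$ for which there are $d\in\operatorname{Ped}(D(U))_+$ and positive numbers $\varepsilon_n\to0$ with
$$\|y_n\|_\tau^2\le\varepsilon_n\tau(d)\qquad\text{for all }\tau\in T(D).\tag{3}$$
Let $J(U)=J_D(U)$ be the closure of their image in $D_\infty$, and put $J=J(X)$. Congruence of maps into $D_\infty$ always means congruence modulo $J$.

**Lemma 3.1.**

1. *$J(U)$ is an ideal of $M(D)_\infty$. The set $N_D(U)$ is an ideal of $M(D)$ containing $D(U)$, and $N_D(U)D=D(U)$. Equivariant homomorphisms, and the maps $y\mapsto y\otimes w$ for $w\in\mathcal W$, preserve the ideals $J(U)$.*
2. *$J(U)$ is contained in the ideal of $D_\infty$ generated by $D(U)$.*
3. *Let $y\in N_D(U)$, and let $(x_n),(x_n')$ be bounded in $M(D)$. If $x_nd\to0$ for all $d\in D$, and $x_nyx_n'\in D$ for all $n$, then $(x_nyx_n')\in J(U)$.*
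4. *Let $C$ be $\mathcal Z$ or $\mathcal W$, and let $(z_n)$ be bounded in $C$ with $\tau_C(z_n^*z_n)\to0$. Then $(b\otimes z_n)\in J_{D\otimes C}(U)$ for $b\in D(U)$. Moreover $D(U)\otimes M(\mathcal W)\subseteq N_{D\otimes\mathcal W}(U)$.*

*Proof.* (1) The ideal properties follow from $\|y^*\|_\tau=\|y\|_\tau$ and $\|xy\|_\tau\le\|x\|\|y\|_\tau$. The trace that is $0$ on $D(U)_+$ and $\infty$ elsewhere shows that $N_D(U)D\subseteq D(U)$. For the last assertion, pull traces back along the homomorphism, or along $d\mapsto d\otimes w^*w$. These maps preserve Pedersen ideals.

(2) Let $(y_n)$ satisfy (3). The element $d$ is dominated by a finite sum of positive elements having local units in $D(U)$. Replacing $d$ by their direct sum, we may assume $gd=d$ for a positive contraction $g\in D(U)$. Given $\delta>0$, strict comparison gives $(y_n^*y_n-\delta)_+\precsim d$ for large $n$. Hence $(y_n^*y_n-2\delta)_+=x_n^*x_n$ with $gx_n=x_n$. The sequence $(x_n)$ is bounded, so the claim follows.

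(3) Multiplying $x_n$ on the left by members of an approximate unit, we may assume $x_n\in D$. We may then assume $y\in N_D^0(U)$. Take $y_m'\in D$ with $\|y-y_m'\|_\tau^2\le\tau(d)/m$. If $m(n)\to\infty$ slowly enough, then $x_ny'_{m(n)}\to0$. The representative $x_n(y-y'_{m(n)})x_n'$ satisfies (3).

(4) We may take $b\in\operatorname{Ped}(D(U))$. The map $c\mapsto\tau(b^*b\otimes c)$ is a lower semicontinuous trace on $C$, hence a possibly infinite multiple of $\tau_C$. This persists on $M(C)$. Both claims follow with $d=b^*b\otimes c_0$ for a fixed nonzero $c_0\in C_+$. For the second, approximate $b\otimes m$ by $b\otimes mw_n$. ∎

For an admissible algebra $A$, fix a dense sequence $(a_k)$ in $A_+$ and put
$$\mathscr A=\{(a_k-q)_+:k\in\mathbb N,\ q\in\mathbb Q_{>0}\}.$$
For every $U$, the set $\mathscr A\cap\operatorname{Ped}(A(U))$ spans a dense subspace of $A(U)$. Write $A(U_a)$ for the ideal generated by $a$.

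## 4. Absorption, lifting and uniqueness

In this section $A$ and $D$ are admissible. For the rest of the paper, fix a nonzero $h\in\mathcal Z_+$ with nonzero annihilator.

Let $0\to I\to E\xrightarrow{\pi}A\to0$ be an extension of separable algebras and let $\lambda:E\to D_\infty$ be a homomorphism. Put $R=\{x\in D_\infty:\lambda(I)x=0\}$. We call $\lambda$ **large** if, for every $U$, the ideal generated by $\lambda(\pi^{-1}(A(U)))R$ contains $D(U)$.

**Lemma 4.1 (absorption).** *Let $\lambda$ be large. Let $\nu:C\to D_\infty$ be a homomorphism with $C$ separable. Let $\sigma$ be a representation of $A$ on a Hilbert $C$-module $H$ such that $\nu\langle\xi,\sigma(a)\eta\rangle\in J(U)$ for $a\in A(U)$. Then there is a linear map $V:H\to(D\otimes\mathcal Z)_\infty$ with*
$$V(\xi)^*V(\eta)=\nu\langle\xi,\eta\rangle\otimes1,\qquad(\lambda(e)\otimes1)V(\xi)=V(\sigma(\pi e)\xi),\qquad V(\xi)^*(d\otimes h)=0$$
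*for all $e\in E$ and $d\in D$.*

*Proof. Step 1.* Let $\rho:A\to D_\infty$ be c.p. with $\rho(A(U))\subseteq J(U)$ for all $U$. We show that $\rho\pi\otimes1$ is a point-norm limit of maps $y^*(\lambda(\cdot)\otimes1)y$, where $y\in(D\otimes\mathcal Z)_\infty$ and $(1\otimes h)y=0$.

Lift $\rho$ to c.p. maps $\rho_n$ by the Choi–Effros theorem, and put
$$\rho'(a)=\Big(\sum_{l\le k_n}t_l\rho_n(a)t_l^*\Big)_n .$$
The relations $\rho(a)\in J(U_a)$, for $a\in\mathscr A$, are witnessed by countably many estimates (3). Choose $k_n\to\infty$ so that $k_n\varepsilon_n\to0$ in each of them. Then $\rho'(A(U))\subseteq J(U)$ for all $U$.

The set $R$ is a right ideal, invariant under $\lambda(E)$. So the maps $\pi(e)\mapsto\sum_ix_i^*\lambda(e)x_i$, with $x_i\in R$, are well defined on $A$ and form an operator convex cone. By largeness and polarisation, their values at $a$ generate an ideal containing $D(U_a)$. This ideal contains $\rho'(a)$ by Lemma 3.1(2). By (F3), $\rho'\pi$ is a point-norm limit of maps $\sum_{i=1}^mx_i^*\lambda(\cdot)x_i$.

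Given such a sum, Glimm's lemma in the annihilator of $h$ provides $z_1,\dots,z_m\in\mathcal Z$ with $hz_i=0$ and $z_i^*z_j=\delta_{ij}p$ for some $p\ne0$. By simplicity there are $v_1,\dots,v_r\in\mathcal Z$ with $\sum v_l^*pv_l=1$. Put
$$y=\sum_{i,l}x_it_l\otimes z_iv_l,\qquad v=\sum_lt_l\otimes p^{1/2}v_l .$$
Then $v$ is an isometry and
$$y^*(\lambda(e)\otimes1)y=v^*\Big(\sum_ix_i^*\lambda(e)x_i\otimes1\Big)v .$$
Since $k_n\ge r$ eventually, $v^*(\rho'(a)\otimes1)v=\rho(a)\otimes1$. This proves Step 1.

*Step 2.* Let $(\xi_k)$ be dense in $H$. We seek $y_k\in(D\otimes\mathcal Z)_\infty$ with
$$y_k^*(\lambda(e)\otimes1)y_l=\nu\langle\xi_k,\sigma(\pi e)\xi_l\rangle\otimes1\quad(e\in E^\sim),\qquad y_k^*(D\otimes h)=0.\tag{4}$$
Then $V(\xi_k)=y_k$ extends to the required map. The intertwining relation follows by expanding the square of the difference of its two sides. The case $e=1$ bounds the norms, so by a diagonal argument it suffices to satisfy finitely many of the conditions (4) approximately.

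Choose $m(n)$ growing so fast that the isometries $s_i=(t_{m(n)+i})_n$ satisfy $\lambda(E)s_i=Ds_i=0$. Embed $H$ in $\ell^2(C)$, and put $Y((c_i))=\sum s_i\nu(c_i)\otimes1$. Let $c\in E$ be a positive contraction far out in an approximate unit.

Apply Step 1 to $\rho(a)=\sum_{k,l\le m}t_k\,\nu\langle\xi_k,\sigma(a)\xi_l\rangle\,t_l^*$. Test it on the elements $cec$, where $e$ runs through the given finite subset of $E^\sim$. With the resulting $y$, put
$$y_k=(\lambda(c)\otimes1)\,y\,(t_k\otimes1)+Y\big((1-\sigma(\pi c)^2)^{1/2}\xi_k\big).$$
The second summand is annihilated by $\lambda(E)\otimes 1$. So (4) holds approximately for $e=1$. It holds approximately for $e\in E$ because $cec$ is close to $e$. The last condition of (4) holds exactly. ∎

**Proposition 4.2 (lifting).** *Take an extension with section $c$ as in (K3). Let $\lambda:E\to D_\infty$ be large, with $\lambda(I(U))\subseteq J(U)$ for all $U$. Let $x\in KK_X(A,E)$ satisfy $\pi_*x=1_A$.*

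*Then there are an extension $0\to I'\to E'\xrightarrow{\pi'}A\to0$ of separable $X$-algebras, equivariant homomorphisms $j:E\to E'$ and $s:A\to E'$, and a homomorphism $\lambda':E'\to(D\otimes\mathcal Z)_\infty$, such that:*

1. *$\pi'j=\pi$, $\ \pi's=\mathrm{id}_A$, $\ [s]=j_*x$, and $E'(U)=j(E(U))+I'(U)$;*
2. *$\lambda'j=\lambda\otimes1$ and $\lambda'(I'(U))\subseteq J(U)$;*
3. *the homomorphism $\varphi=\lambda's$ satisfies $\varphi(a)-\lambda(c(a))\otimes1\in J(U)$ for $a\in A(U)$;*
4. *$\varphi(a)(d\otimes h)=\lambda(c(a))d\otimes h$ whenever $d\in D$ and $\lambda(I)d=0$.*

*Proof.* Let $\sigma$ be an equivariant representation of $A$ on a Hilbert $I$-module $H$. Put
$$j(e)=(\pi e,\ e\oplus\sigma(\pi e))\in A\oplus\mathcal B(I\oplus H),\qquad E^\sigma=j(E)+\mathcal K(I\oplus H).$$
This is an extension of $A$, with ideals $E^\sigma(U)=j(E(U))+\mathcal K((I\oplus H)I(U))$.

Let $\xi$ be the class of the given extension. Its pullback along $\pi$ splits, so $\xi=\xi\circ[\pi]\circ x=0$. By (K3), some $E^{\sigma_0}$ has an equivariant splitting $s_0$. Write $j_0:E\to E^{\sigma_0}$ for the canonical map.

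The pair $(j_0,s_0\pi)$ defines a class $\zeta\in KK_X(E,I)$, whose image in $KK_X(E,E^{\sigma_0})$ is $[j_0]-[s_0\pi]$. So the image of $\zeta\circ x$ is $j_{0*}x-[s_0]$. Represent $\zeta\circ x$ by an equivariant Cuntz pair $(\alpha,\beta)$. Put $\sigma=\sigma_0\oplus\beta$, $E'=E^\sigma$ and $s=s_0\oplus\alpha$. If $j_1:E^{\sigma_0}\to E'$ is the map that adds $\beta$, then
$$[s]=j_{1*}[s_0]+j_{1*}(j_{0*}x-[s_0])=j_*x.$$

Apply Lemma 4.1 to $\sigma$, with $\nu=\lambda|_I$. Since $(\lambda(I)\otimes1)V(H)=0$, the map $\widetilde V(y,\eta)=\lambda(y)\otimes1+V(\eta)$ on $I\oplus H$ respects inner products. It induces a homomorphism on $I'=\mathcal K(I\oplus H)$, sending the rank-one operator $\theta_{\eta,\eta'}$ to $\widetilde V(\eta)\widetilde V(\eta')^*$.

This homomorphism agrees with $\lambda\otimes1$ on $j(E)\cap I'=j(I)$, and $\widetilde V$ intertwines $j$ with $\lambda\otimes1$. So the two maps combine to a homomorphism $\lambda'$ on $E'$.

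Property (2) holds because $\widetilde V(\eta y)=\widetilde V(\eta)(\lambda(y)\otimes1)\in J(U)$ for $y\in I(U)$. Property (3) follows, since $s(a)-j(c(a))\in I'(U)$ for $a\in A(U)$. Property (4) holds because $\widetilde V(\eta)^*(d\otimes h)=0$ for such $d$. ∎

For homomorphisms $\varphi,\psi:A\to D_\infty$, put $R=\{x:\varphi(a)x=\psi(a)x\text{ for all }a\}$. We say that they have a **common large part** if, for every $U$, the ideal generated by $\varphi(A(U))R$ contains $D(U)$.

**Proposition 4.3 (uniqueness).** *Let $\varphi,\psi:A\to D_\infty$ be congruent homomorphisms with a common large part. If $\langle\varphi,\psi\rangle=0$ in $KK_X(A,J)$, then $\varphi\approx\psi$.*

*Proof.* Let $E\subseteq D_\infty\oplus A$ be generated by the elements $(\varphi(a),a)$ and $(\psi(a),a)$, with coordinate maps $\lambda$ and $\pi$. The ideal $I=\ker\pi\subseteq J$ is generated by the differences $\varphi(a)-\psi(a)$. Since $R$ is invariant under $\lambda(E)$, it is annihilated by $I$. So $\lambda$ is large.

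Choose a separable algebra $C$ with $I\subseteq C\subseteq J$ in which the class vanishes. It is the class of the pair $(\varphi,\psi)$ acting on $H_0=\overline{IC}$. Take $\sigma$, $H$ and $u_n=1+k_n$ from (K2). Take $V$ from Lemma 4.1, with $\nu$ the inclusion.

As in the previous proof, $(\xi_0,\xi)\mapsto\xi_0\otimes1+V(\xi)$ induces a homomorphism $\Lambda:\mathcal K(H_0\oplus H)\to(D\otimes\mathcal Z)_\infty$. It is an $E$-bimodule map and sends $y\in I$ to $y\otimes1$. With $\tilde u_n=1+\Lambda(k_n)$ we therefore have
$$\tilde u_n(\varphi(a)\otimes1)\tilde u_n^*-\psi(a)\otimes1=\Lambda\big(u_n(\varphi\oplus\sigma)(a)u_n^*-(\psi\oplus\sigma)(a)\big)\to0.$$
Now use (F1). ∎

**Proposition 4.4.** *Let $\varphi:A\to D$ be a homomorphism such that $\varphi(A(U))$ generates the ideal $D(U)$ for each $U$. Let $u\in M(D)_\infty$ be a unitary such that $\operatorname{Ad}(u)\varphi$ is congruent to $\varphi$. Then*
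$$\langle\varphi\otimes1,\operatorname{Ad}(u)\varphi\otimes1\rangle=0\quad\text{in }KK_X(A,J_{D\otimes\mathcal Z}).$$

*Proof.* Represent $u$ by unitaries $u_n$. Put $v=(v_n)=(u_n\otimes z)$, with $z$ a Haar unitary, and $d_a=\varphi(a)\otimes1$.

For $a\in\mathscr A$ and every $m$ we have $[g_m(v),d_a]\in J(U_a)$. Since $d_a$ generates $(D\otimes\mathcal Z)(U_a)$, each positive $d$ in the Pedersen ideal of this ideal satisfies $\tau(d)\le C_d\,\tau(d_a)$ for all $\tau$. Hence, for large $n$, the commutator $[g_m(v_n),d_a]$ is within $1/m$ in norm of an element $y$ with $\|y\|_\tau^2\le\tau(d_a)/m$ for all $\tau$.

Let $m(n)\to\infty$ slowly enough, and put $k=(g_{m(n)}(v_n))_n$. Then $[k,d_a]\in J(U)$ for $a\in\mathscr A\cap\operatorname{Ped}(A(U))$, and hence for all $a\in A(U)$.

Suppose $\tau(d_a^2)<\infty$. For each $l$, the functional $z'\mapsto\tau(d_a(u_n^l\otimes z')d_a)$ is bounded and tracial on $\mathcal Z$, so it is a multiple of $\tau_{\mathcal Z}$. It follows that
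$$\tau(d_af(v_n)d_a)=\tau(d_a^2)\int_{\mathbb T}f\qquad(f\in C(\mathbb T)).\tag{5}$$
Put $v'=e^{-ik}v$. By (5), both $\|(v_n'-1)d_a\|_\tau^2$ and $\|d_a(v_n'-1)\|_\tau^2$ are at most $4\cdot2^{-m(n)}\tau(d_a^2)$, for every $\tau$. Lemma 2.1 applies to $v=e^{ik}v'$, and $\operatorname{Ad}(v)(\varphi\otimes1)=\operatorname{Ad}(u)\varphi\otimes1$. ∎

## 5. Existence

An *isomorphism over $X$* is an isomorphism that is equivariant together with its inverse.

**Theorem 5.1.** *Let $A,B$ be admissible, let $\Phi:A\otimes\mathcal W\to B\otimes\mathcal W$ be an isomorphism over $X$, and let $\kappa\in KK_X(A,B)$ satisfy (1). Then there is an equivariant homomorphism $\varphi_0:A\to B$ such that:*

* *$[\varphi_0]=\kappa$ in $KK_X(A,B_\infty)$;*
* *$\varphi_0\otimes\mathrm{id}_{\mathcal W}$ is approximately unitarily equivalent to an isomorphism over $X$ that induces the same map on traces as $\Phi$.*

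*Proof. Step 1: a homomorphism into the sequence algebra.* Put $\theta=\Phi\iota_A$. Choose a separable $N_0\subseteq N_{B\otimes\mathcal W}$, containing $\iota_B(B)$ and $\theta(A)$, in which (1) holds. Form the $X$-algebra
$$E=\{(b,f,a)\in B\oplus C([0,1],N_0)\oplus A:\ f(0)=\iota_B(b),\ f(1)=\theta(a)\}.$$
Its projection $\pi$ onto $A$ has the equivariant section $c(a)=(0,t\theta(a),a)$. Let $I=\ker\pi$.

Represent $\kappa$ and $1_A$ by maps on $qA$. Together with a homotopy witnessing (1), they form a map $qA\to E\otimes\mathcal K$. So there is $x\in KK_X(A,E)$ that projects to $\kappa$ and to $1_A$.

Let $e=(e_n)$ be an approximate unit of $B\otimes\mathcal W$ that is quasicentral for $N_0$. There is a homomorphism $f\mapsto f(e)$ from $C([0,1],N_0)$ to $M(B\otimes\mathcal W)_\infty$, given by $g\otimes y\mapsto g(e)y$. If $f(0)=0$, then $f(e)\in(B\otimes\mathcal W)_\infty$. Hence we obtain
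$$\lambda:E\to(B\otimes\mathcal W^\sim)_\infty\subseteq(B\otimes\mathcal Z)_\infty,\qquad\lambda(b,f,a)=f(e).$$
For $y\in B\otimes\mathcal W$ we have $\lambda(b,f,a)y=\theta(a)y$. The products $\theta(a)y$ with $a\in A(U)$ generate the ideal $B(U)\otimes\mathcal Z$. So $\lambda$ is large.

Next we show $\lambda(I(U))\subseteq J(U)$. The ideal $I(U)$ is densely spanned by two kinds of elements.

* The first kind is $(0,g\otimes y,0)$, with $g\in C_0(0,1)$ and $y\in N_0(U)$. It maps into $J(U)$ by Lemma 3.1(3).
* The second kind is $(b,(1-t)\iota_B(b),0)$, with $b\in B(U)$. It maps to $(1-e)(b\otimes1)$. This equals $\big((1-e_n)(b\otimes(1-w_{m(n)}))\big)_n$ if $m(n)\to\infty$ slowly enough, so it lies in $J(U)$ by Lemma 3.1(4).

Put $D=B\otimes\mathcal Z\otimes\mathcal Z$. Proposition 4.2 gives $E',j,s,\lambda'$ and $\varphi=\lambda's:A\to D_\infty$. We have
$$\varphi(a)(y\otimes h)=\theta(a)y\otimes h\qquad(y\in B\otimes\mathcal W),\tag{6}$$
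$$\varphi(a)-\big(\Phi(a\otimes w_n)\otimes1\big)_n\in J(U)\qquad(a\in A(U)).\tag{7}$$
For (7), note that $\lambda(c(a))=e\theta(a)$, and apply Lemma 3.1(3) to $(e_n-\Phi(1\otimes w_n))\theta(a)$.

The maps $(b,f,a)\mapsto f(te)$ form an equivariant homotopy from $(b,f,a)\mapsto b\otimes1$ to $\lambda$. So $[\varphi]=(\lambda\otimes1)_*x$ is the image of $\kappa$ in $KK_X(A,D_\infty)$.

*Step 2: a genuine homomorphism.* Let $r(n)\to\infty$. The sequences $(1-t)e_n+te_{r(n)}$ are quasicentral approximate units. They define a point-norm continuous path of homomorphisms from $\lambda$ to $r^*\lambda$. All its members are congruent by Lemma 3.1(3). So $\langle\lambda,r^*\lambda\rangle=0$.

By Proposition 4.2(1) and (2), $\lambda'$ and $r^*\lambda'$ are also congruent. Therefore
$$\langle\varphi,r^*\varphi\rangle=\langle\lambda',r^*\lambda'\rangle\circ[s]=\langle\lambda',r^*\lambda'\rangle\circ[j]\circ x=\langle\lambda\otimes1,r^*\lambda\otimes1\rangle\circ x=0.$$
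Equation (6) also holds for $r^*\varphi$, so $\varphi$ and $r^*\varphi$ have a common large part. Proposition 4.3 gives $\varphi\approx r^*\varphi$. By (F4), $\varphi$ is unitarily equivalent to a homomorphism $\varphi_0:A\to D$. It is equivariant and has the same class as $\varphi$ in $KK_X(A,D_\infty)$.

*Step 3: tensoring with $\mathcal W$.* By (F2) there are isomorphisms $\rho_n:\mathcal Z\otimes\mathcal W\to\mathcal W\otimes\mathcal W$ converging to the identity on $\mathcal W\otimes\mathcal W$. Put $\mu_n(w)=\rho_n(1\otimes w)$. Then $\mu_n(w)\to1\otimes w$ strictly. In particular, $\mu_n(w)-w_n\otimes w\to0$ in the $2$-norm of the trace.

Let $\epsilon:B\otimes\mathcal W\otimes\mathcal W\to D\otimes\mathcal W$ be the map $b\otimes w\otimes w'\mapsto b\otimes w\otimes1\otimes w'$, and put
$$\chi_n=\epsilon\circ(\Phi\otimes\mathrm{id}_{\mathcal W})\circ(\mathrm{id}_A\otimes\mu_n):A\otimes\mathcal W\to D\otimes\mathcal W.$$
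By (F2), $\epsilon$ is approximately unitarily equivalent to an isomorphism, and all the $\mu_n$ are approximately unitarily equivalent to one isomorphism. So all the $\chi_n$ are approximately unitarily equivalent to one isomorphism $\Psi$ over $X$. It acts on traces as $\Phi$ does.

By (7) and Lemma 3.1, $\chi=(\chi_n)$ is congruent to $\varphi\otimes\mathrm{id}_{\mathcal W}$. By (6), for $y\in B\otimes\mathcal W$,
$$\chi(a\otimes w)(y\otimes h\otimes w')=\theta(a)y\otimes h\otimes ww'=(\varphi(a)\otimes w)(y\otimes h\otimes w').$$
So these maps have a common large part. Also $KK_X(A\otimes\mathcal W,J)=0$, since $\mathcal W$ is $KK$-contractible. Proposition 4.3 gives $\varphi\otimes\mathrm{id}_{\mathcal W}\approx\chi$. Hence $\varphi_0\otimes\mathrm{id}_{\mathcal W}\approx\Psi$.

Finally, identify $D$ with $B$ using (F1). ∎

## 6. Rigidity

**Theorem 6.1.** *Let $\varphi:A\to B$ be an equivariant homomorphism of admissible algebras. Suppose $[\varphi]\in KK_X(A,B)$ is invertible, and $\varphi\otimes\mathrm{id}_{\mathcal W}\approx\Psi$ for an isomorphism $\Psi$ over $X$. Then $\varphi$ is approximately unitarily equivalent to an isomorphism.*

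*Proof.* The hypothesis implies that $\varphi$ is injective and that $\varphi(A(U))$ generates $B(U)$.

We first reduce to nondegenerate $\varphi$. Since $A$ is stable, $\overline{\varphi(A)B}$ is an infinite multiple of a full countably generated Hilbert $B$-module. So there is a unitary $T:\overline{\varphi(A)B}\to B$ [La, Chapter 7]. For an approximate unit $(c_n)$ of $A$, the elements $T(\varphi(c_n))$ implement an approximate Murray–von Neumann equivalence between $\varphi$ and $T\varphi(\cdot)T^*$. So these maps are approximately unitarily equivalent. By Lemma 2.2 the second satisfies our hypotheses, and it is nondegenerate. We replace $\varphi$ by it.

*Step 1: a left inverse.* Put $\Theta(b)=\Psi^{-1}(b\otimes1)\in N_{A\otimes\mathcal W}$. The endomorphism $\alpha=\Psi^{-1}(\varphi\otimes\mathrm{id}_{\mathcal W})$ is nondegenerate and approximately inner. Choose unitaries $u_n\in(A\otimes\mathcal W)^\sim$ with $\operatorname{Ad}u_n\to\alpha$, so fast that $\|(\operatorname{Ad}u_n-\alpha)(a\otimes w_n)\|\to0$ for all $a\in A$.

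In $(A\otimes\mathcal W^\sim)_\infty\subseteq(A\otimes\mathcal Z)_\infty$ define
$$\theta(b)=\big(\Psi^{-1}(b\otimes w_n)\big)_n,\qquad\gamma(a)=\big(u_n(a\otimes1)u_n^*\big)_n .$$
By Lemma 3.1(4), $\gamma(a)-\theta(\varphi(a))\in J(U)$ for $a\in A(U)$.

Let $E\subseteq(A\otimes\mathcal Z)_\infty\oplus B$ be generated by the elements $c(b)=(\theta(b),b)$ and $i(a)=(\gamma(a),\varphi(a))$. Let $\lambda$ and $\pi$ be its coordinate maps, and let $I=\ker\pi$. Every $(x,b)\in E$ satisfies
$$xy=\Theta(b)y\qquad(y\in A\otimes\mathcal W).\tag{8}$$
This is clear for $c(b)$. For $i(a)$ it holds on $\alpha(A\otimes\mathcal W)$, and hence everywhere by nondegeneracy. So $\lambda$ is large.

Put
$$E(U)=\{(x,b)\in E:\ b\in B(U),\ x-\theta(b)\in J(U)\}.$$
This closed self-adjoint subspace is an ideal. Indeed, for $(x',b')\in E$ and $b\in B(U)$, equation (8) and Lemma 3.1(3) give
$$x'\theta(b)-\theta(b'b)=\big((x_n'-\Theta(b'))\,\Theta(b)\,\Psi^{-1}(1\otimes w_n)\big)_n\in J(U).$$
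Thus $E$ is an $X$-algebra, the maps $c$ and $i$ are equivariant, and $\lambda(I(U))\subseteq J(U)$.

Since $\pi i=\varphi$, Proposition 4.2 applies to the class $[i]\circ[\varphi]^{-1}$. It gives $E',j,s,\lambda'$ with $[s\varphi]=[ji]$, and a homomorphism
$$\psi=\lambda's:B\to(A\otimes\mathcal Z\otimes\mathcal Z)_\infty .$$
The maps $\lambda's\pi'$ and $\lambda'$ are congruent. Let $\omega$ be their difference class. Then
$$\langle\psi\varphi,\gamma\otimes1\rangle=\omega\circ[ji]=\omega\circ[s\varphi]=\langle\psi\varphi,\psi\varphi\rangle=0.$$
By (8) and Proposition 4.2(4), $\psi\varphi$ and $\gamma\otimes1$ agree on the elements $y\otimes h$ with $y\in A\otimes\mathcal W$. This gives them a common large part. Proposition 4.3 yields
$$\psi\varphi\approx\mathrm{id}_A\otimes1\otimes1.\tag{9}$$

*Step 2: it is also a right inverse.* The endomorphism $\beta=(\varphi\otimes\mathrm{id}_{\mathcal W})\Psi^{-1}$ is approximately inner. Choose $v=(v_n)$ for $\beta$ as $(u_n)$ was chosen for $\alpha$. Define maps $B\to(B\otimes\mathcal Z\otimes\mathcal Z)_\infty$ by
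$$\psi_1=(\varphi\otimes\mathrm{id}\otimes\mathrm{id})_\infty\circ\psi,\qquad\psi_2(b)=v(b\otimes1)v^*\otimes1 .$$
For $b\in B(U)$, both values equal $(\beta(b\otimes w_n)\otimes1)_n$ modulo $J(U)$. So the maps are congruent. They have a common large part, because for $y\in B\otimes\mathcal W$,
$$\psi_1(b)(\beta(y)\otimes h)=\beta((b\otimes1)y)\otimes h=\psi_2(b)(\beta(y)\otimes h).$$

By (9), both $\psi_1\varphi$ and $\psi_2\varphi$ are unitary conjugates of $\varphi\otimes1\otimes1$. After conjugating both by one unitary, Proposition 4.4 applies. It gives $\langle\psi_1\otimes1,\psi_2\otimes1\rangle\circ[\varphi]=0$. Since $[\varphi]$ is invertible, $\langle\psi_1\otimes1,\psi_2\otimes1\rangle=0$. Proposition 4.3 and (F1) yield
$$\psi_1\approx\mathrm{id}_B\otimes1\otimes1.\tag{10}$$

*Step 3: intertwining.* Identify $A\otimes\mathcal Z\otimes\mathcal Z$ with $A$, and likewise for $B$, using (F1). Then $\varphi\otimes\mathrm{id}\otimes\mathrm{id}$ becomes a map approximately unitarily equivalent to $\varphi$. So (9) and (10) give $\psi:B\to A_\infty$ with $\psi\varphi\approx\mathrm{id}_A$ and $\varphi_\infty\psi\approx\mathrm{id}_B$.

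After conjugating $\psi$, we have $\psi\varphi=\mathrm{id}_A$ and $\varphi_\infty\psi=\operatorname{Ad}u$ on $B$, for a unitary $u\in(B^\sim)_\infty$. Then $u$ commutes with $\varphi(A)$ and $uBu^*\subseteq\varphi(A)_\infty$. Apply (F5). ∎

**Proof of Theorem A.** An isomorphism $\gamma:A\to B$ gives the compatible pair $\Phi=\gamma\otimes\mathrm{id}_{\mathcal W}$, $\kappa=[\gamma]$.

Conversely, given $F$ and $\kappa$, take $\Phi$ from (O) and $\varphi_0$ from Theorem 5.1. By Lemma 2.2, $[\varphi_0]$ is invertible. By Theorem 6.1, $\varphi_0$ is approximately unitarily equivalent to an isomorphism. This isomorphism has the same trace map as $\varphi_0$ and the same class in $KK_X(A,B_\infty)$. ∎

**Proof of Theorem B.** Necessity follows from Lemma 2.2. Conversely, if $T(\varphi)$ is an isomorphism, then by (O) the map $\varphi\otimes\mathrm{id}_{\mathcal W}$ is approximately unitarily equivalent to an isomorphism. Apply Theorem 6.1. ∎

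## 7. The pairing

**Proposition 7.1.** *Let $B$ be admissible and let $\alpha$ be an approximately inner automorphism of $D=B\otimes\mathcal W$. Then $[\alpha\iota_B]=[\iota_B]$ in $KK_X(B,N_D)$. Consequently, if (1) holds for $\Phi$, it holds for $\alpha\Phi$.*

*Proof.* Write $\iota=\iota_B$ and $\mathcal W=\mathcal W\otimes\mathcal Z\otimes\mathcal Z\otimes\cdots$. Choose positive contractions $c_m$ in the first factor with $\tau_{\mathcal W}((1-c_m)^2)\le2^{-m}$.

Choose unitaries $u_m\in D^\sim$, each involving finitely many tensor factors, with $\operatorname{Ad}u_m\to\alpha$. Let $z_m$ be a Haar unitary in a factor $\mathcal Z$ not used by $u_m$ or $u_{m+1}$, and put $v_m=u_m^*u_{m+1}z_m$. If the convergence is fast enough, then for all $b\in B$,
$$\|(\operatorname{Ad}u_m-\alpha)(b\otimes c_m)\|\to0,\qquad\|[g_m(v_m),b\otimes c_m]\|\to0 .$$
Put $k_m=g_m(v_m)$, $v_m'=e^{-ik_m}v_m$ and $\theta_m=\operatorname{Ad}(u_m)\iota$.

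Let $b\in\operatorname{Ped}(B(U))_+$, and consider the four sequences
$$[k_m,\iota(b)],\qquad(v_m'-1)\iota(b),\qquad\iota(b)(v_m'-1),\qquad\theta_m(b)-\alpha\iota(b).$$
Each is the sum of a norm-null sequence in $D(U)$ and a bounded sequence $y_m\in N_D^0(U)$ with $\|y_m\|_\tau^2\le C2^{-m}\tau(b^2\otimes1)$. For the first and last, write $1=c_m+(1-c_m)$. For the other two, use (5). The single element $d=b^2\otimes c_1$ witnesses membership in $N_D^0(U)$ for every $y_m$. So the direct sum of each of the four sequences lies in $N_D(U)$.

Lemma 2.1 now gives $\langle\bigoplus\iota,\bigoplus\operatorname{Ad}(v_m)\iota\rangle=0$. Conjugating by $\bigoplus u_m$, we get $\langle\bigoplus\theta_m,\bigoplus\theta_{m+1}\rangle=0$. Hence
$$\langle\theta_1,\alpha\iota\rangle+\Big\langle\bigoplus\theta_{m+1},\bigoplus\alpha\iota\Big\rangle=\Big\langle\bigoplus\theta_m,\bigoplus\alpha\iota\Big\rangle=\Big\langle\bigoplus\theta_{m+1},\bigoplus\alpha\iota\Big\rangle .$$
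Thus $[\iota]-[\alpha\iota]=\langle\theta_1,\alpha\iota\rangle=0$. For the last assertion, apply $\alpha_*$ to (1). ∎

**Proof of Corollary C.** Tensoring with $\mathcal K\otimes\mathcal Z_0$ changes neither the trace cone nor the $KK_X$-class. So the condition is necessary.

By [LN, Theorem 7.4], the trace identifies $K_0(M(\mathcal Z_0\otimes\mathcal W))=K_0(M(\mathcal W))$ with $\mathbb R$. The algebra $\mathcal Z_0$ is $KK$-equivalent to $\mathbb C$, and its trace vanishes on $K_0(\mathcal Z_0)$. Hence the map $\mathcal Z_0\to M(\mathcal Z_0\otimes\mathcal W)$, $y\mapsto y\otimes1$, is $KK$-trivial in some separable subalgebra $S$.

By Lemma 3.1(4), $\iota_{A\otimes\mathcal K\otimes\mathcal Z_0}$ factors equivariantly through the induced map into $A\otimes\mathcal K\otimes S$. So its class is zero, and likewise for $B$. Both sides of (1) therefore vanish, and Theorem A applies. ∎

## 8. The $K$-theory of $N$, and algebras with one ideal

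The next theorem extends the computation of $K_*(M(\mathcal W))$ in [LN].

**Theorem 8.1.** *Let $B$ be admissible, let $D=B\otimes\mathcal W$, and let $U\subseteq X$ be compact and open. Then $K_1(N_D(U))=0$, and evaluation of traces is an isomorphism $\rho:K_0(N_D(U))\to\operatorname{Aff}(B(U))$.*

*Proof.* Write $N=N_D(U)$ and $N^0=N_D^0(U)$. By compactness there are a positive contraction $b\in\operatorname{Ped}(B(U))$ and $\eta>0$ with $\|b+\mathfrak p\|\ge\eta$ for all $\mathfrak p\in U$. Write $\tau(b)=\tau(b\otimes1)$.

For $d\in\operatorname{Ped}(D(U))_+$ and full $g\in D(U)_+$, there are constants $C$ with
$$\tau(d)\le C\tau(b),\qquad\tau(b)\le C\,d_\tau(g)\qquad\text{for all }\tau\in T(D).$$
So $\tau(b)$ may replace $\tau(d)$ in the definition of $N^0$, and each $y\in N^0$ satisfies $\|y\|_\tau^2\le C\tau(b)$. Identify $\operatorname{Aff}(B(U))$ with the continuous affine functions on the compact base $\{\tau(b)=1\}$.

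We use three further facts.

* The dense ideal $N^0$ contains every projection of $N$.
* If $(y_m)$ is bounded in $N^0$ and $\|y_m\|_\tau^2\le C2^{-m}\tau(b)$, then $\bigoplus y_m\in N^0$.
* Every separable subset of $M(D)$ lies in a separable $\mathcal Q$-stable subalgebra [FS]. The same then holds for $N$ and its corners.

*Step 1: small projections.* Let $w\in\mathcal W$ be a positive contraction whose spectral distribution is Lebesgue measure on $[0,1]$. For $0<\delta\le1$ put
$$c=(\delta b\otimes1+1\otimes w-1)_+\in D(U).$$
By Kasparov's stabilisation theorem, $\overline{cD}\cong R_\delta D$ for a projection $R_\delta\in M(D)$. Let $c'\in R_\delta DR_\delta$ correspond to $c$.

In every primitive quotient of $D(U)$, the spectrum of $c'$ contains $[0,\delta\eta]$. So $f(c')$ is full in $D(U)$ for each nonzero $f\in C_0(0,\delta\eta)$. When $\tau(b)<\infty$, the joint distribution of $b\otimes1$ and $1\otimes w$ is a product measure. Thus $\tau(R_\delta)=\delta\tau(b)$, and the spectral measure of $c'$ on $(0,\varepsilon]$ is at most $C\varepsilon\tau(b)$. By fullness these statements also hold when $\tau(b)=\infty$. Hence $R_\delta\in N^0$.

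*Step 2: comparison.* We claim that for $y\in N^0$ and $\varepsilon>0$ there is $a\in D(U)$ with $0\le a\le y^*y$ and
$$(y^*y-4\varepsilon)_+\precsim(a-\varepsilon)_+\oplus R_\delta.\tag{11}$$

Choose nonzero $f_m\ge0$ with disjoint supports in $(0,\delta\eta)$ shrinking to $0$. Then $d_\tau(f_m(c'))\ge\eta_m\tau(b)$ for some $\eta_m>0$. Choose an increasing approximate unit $(e_m)$ of $D$ with
$$\tau(y^*(1-e_m)y)\le2^{-m-1}\varepsilon\eta_m\tau(b).$$
This is possible by the definition of $N^0$, since each element of the Pedersen ideal is a finite sum of products of two such elements.

Put $a=y^*e_1y$ and $a_m=y^*(e_{m+1}-e_m)y$. Strict comparison gives $(a_m-2^{-m}\varepsilon)_+\precsim f_m(c')$. So there are $x_m\in\overline{f_m(c')D}$ with $x_m^*x_m=(a_m-2^{1-m}\varepsilon)_+$.

The $x_m$ have orthogonal ranges, the series $\sum a_m$ converges strictly, and $c'$ is uniformly small on the ranges of the $x_m$ for large $m$. So $x=\sum x_m$ converges strictly. We have $x=R_\delta x$ and $\|y^*y-a-x^*x\|\le2\varepsilon$, which proves (11).

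In particular $R_\delta$ is full in $N$. So $K_0(N)$ is generated by projections of $N$, and $K_1(N)$ by unitaries in its unital corners. On the base, the trace of a projection is a uniform limit of continuous functions $\|y'\|_\tau^2$. Thus $\rho$ is well defined.

*Step 3: $K_0$.* Let $x=[P]-[Q]$ satisfy $\|\rho(x)\|\le\delta\le1$. Apply (11) to $y=P$. Strict comparison gives $a\precsim Q\oplus R_\delta\oplus R_\delta$, so $P\precsim Q\oplus R_\delta^{\oplus3}$. Taking a complement, we get
$$x=[S]-[S']\quad\text{with}\quad\tau(S),\tau(S')\le4\delta\tau(b)\text{ for all }\tau.\tag{12}$$

Suppose $\rho(x)=0$. Use (12) with $\delta=2^{-m}$ to write $x=[S_m]-[S_m']$. There are projections $T_m$ with
$$S_m\oplus S_{m+1}'\oplus T_m\sim S_m'\oplus S_{m+1}\oplus T_m .$$
The Murray–von Neumann semigroup of a $\mathcal Q$-stable algebra is uniquely divisible. In it, $p+t=q+t$ implies $np+t=nq+t$, and so $p+t/n=q+t/n$. Hence we may assume $\tau(T_m)\le2^{-m}\tau(b)$. Take the direct sum over $m$ and cancel in $K_0(N)$. This gives $[S_1]=[S_1']$, so $x=0$.

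For surjectivity, apply Step 1 to scalar multiples of $b+b'$, where $b'\in\operatorname{Ped}(B(U))_+$. This shows that the range of $\rho$ contains $\tau\mapsto\tau(b')$. So the range is dense. Any continuous affine function is therefore a sum $\sum_{m\ge0}\rho(x_m)$ with $\|\rho(x_m)\|\le2^{-m}$ for $m\ge1$. By (12) and direct sums, it lies in the range.

*Step 4: $K_1$.* Let $v_0$ be a unitary in a corner $P_0NP_0$. We construct inductively unitaries $v_m\in P_mNP_m$ with $\tau(P_m)\le2^{-m}\tau(b)$ for $m\ge1$.

Given $v_m$, choose a unital subalgebra $S\otimes\mathcal Q$ of $P_mNP_m$ and a unitary $v\in S$ with $\|v_m-v\otimes1\|<1$. Let $z\in\mathcal Q$ be a Haar unitary as in (F2). For large $l$, put $v'=e^{-ig_l(v\otimes z)}(v\otimes z)$. Then $v_mv'^*$ is a product of three exponentials whose exponents have norm at most $\pi$.

The element $v'-P_m$ is a function of $v\otimes z$ supported in an arbitrarily short arc. Choose continuous functions $f,f':\mathbb T\to[0,1]$, supported in slightly longer arcs, with $f=1$ on that arc and $f'f=f$. The spectral distribution of $v\otimes z$ is uniform for every finite trace on $S\otimes\mathcal Q$. So $y=f'(v\otimes z)$ satisfies $\|y\|_\tau^2\le\varepsilon'\tau(b)$, with $\varepsilon'$ as small as we wish.

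Put $\delta=2^{-m-2}$ and $P_{m+1}=R_\delta\oplus R_\delta$. For small $\varepsilon'$, (11) and strict comparison give $(y^2-\frac12)_+\precsim P_{m+1}$. Hence $f(v\otimes z)=x^*x$ for a contraction $x\in P_{m+1}NP_m$. The unitary dilation of $x$ conjugates $v'\oplus P_{m+1}$ to $P_m\oplus v_{m+1}$, where
$$v_{m+1}=P_{m+1}+x(v'-P_m)x^*.$$

Now take direct sums over $m$, in the corner of $\bigoplus(P_m\oplus P_{m+1})\in N$. The exponents are uniformly bounded, so $[\bigoplus_{m\ge0}v_m]=[\bigoplus_{m\ge1}v_m]$. Hence $[v_0]=0$. ∎

Let $B$ have exactly one nontrivial ideal $I=B(U)$, and write $N=N_{B\otimes\mathcal W}$. By Theorem 8.1 and the six-term sequence,
$$K_0(N(U))=\operatorname{Aff}(I),\qquad K_0(N)=\operatorname{Aff}(B),\qquad K_0(N/N(U))=\operatorname{Aff}(B)/\operatorname{Aff}(I).$$
Moreover $K_1(N(U))=K_1(N)=0$, and $K_1(N/N(U))$ embeds in $K_0(N(U))$. We define the pairings (2) to be the maps induced by $\iota_B$. The third is determined by the second when $K_0(B)\to K_0(B/I)$ is onto.

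**Proof of Corollary D.** Necessity is clear. For sufficiency we use the UCT for the two-point space [Bo, MN]. For $A$ as in the corollary, and any separable $C$ with a distinguished ideal, it gives an exact sequence
$$0\to\operatorname{Ext}^1(K_{\rm six}(A)[1],K_{\rm six}(C))\to KK_X(A,C)\to\operatorname{Hom}(K_{\rm six}(A),K_{\rm six}(C))\to0.$$
Here $\operatorname{Hom}$ and $\operatorname{Ext}$ are taken among cyclic complexes of length six. The UCT also lifts the given isomorphism of six-term sequences to an invertible $\kappa\in KK_X(A,B)$. Take $\Phi$ from (O).

Since the pairings are intertwined, the computation above shows that the two sides of (1) induce the same map $K_{\rm six}(A)\to K_{\rm six}(N)$. By the usual countable enlargement, choose a separable $\mathcal Q$-stable $N_0\subseteq N$, containing the images of $A$ and $B$, such that $K_{\rm six}(N_0)\to K_{\rm six}(N)$ is injective.

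The complex $K_{\rm six}(N_0)$ is exact and consists of rational vector spaces. So it is a finite direct sum of complexes $V\xrightarrow{\rm id}V$ with $V$ divisible, and is therefore an injective object. The Ext term vanishes, so (1) holds. Apply Theorem A. ∎

**Remarks.** For $X$ a point, the same proof recovers the stable classification of simple separable nuclear $\mathcal Z$-stable UCT algebras.

Stability can be dropped when no quotient of $A\otimes\mathcal K$ contains a nonzero projection. In that case Hilbert modules are classified by their rank functions [Ro2, Theorem 1.2]. So a stable isomorphism preserving the scale $\tau\mapsto\|\tau|_A\|$ yields an isomorphism $A\cong B$. This applies to the algebras classified in [LN, §9].
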